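\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
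\DeclareMathOperator{\rank}{rank}

\title[Deformations of the standard representation]{Deformations of the Standard Representation of Complex Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $SU(n,1)$, $n\ge 2$, placed in $SU(p,q)$ as a diagonal block. For $q=1$ and $\Gamma$ cocompact, Goldman and Millson proved that this standard representation is rigid up to its centralizer. We ask whether the same is true for larger $q$.

It is not. We give one cocompact lattice in $SU(2,1)$ whose standard representation is a limit of discrete, faithful, Zariski-dense representations in $SU(p,q)$ for all even $p\ge16$ and all odd $q\ge 11$, and also for $q=5$. After a twist into a compact group, the same lattice deforms in every $SU(p,q)$ with $p\ge18$ and $q\ge13$. The number of parameters grows quadratically with $p+q$. Rigidity also fails in complex dimension three, for a non-uniform lattice of $SU(3,1)$ in $SU(11,7)$.
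\end{abstract}

\maketitle

\section{Standard Representations of Complex Hyperbolic Lattices}

Let $\Gamma$ be a lattice in $SU(n,1)$, where $n\ge2$. For $p\ge n$ and $q\ge1$, let
\[
\iota_{p,q}\colon SU(n,1)\longrightarrow SU(p,q)
\]
be the inclusion as a diagonal block. Its restriction to $\Gamma$ is the \emph{standard representation}. One may multiply it by a homomorphism from $\Gamma$ to the centralizer of the block, but the image then stays in a proper reductive subgroup. Our subject is the following.

\begin{problem}\label{prob}
Can a small deformation of the standard representation be Zariski-dense in $SU(p,q)$ when $(p,q)\ne(n,1)$?
\end{problem}

For real hyperbolic lattices the analogous problem is well understood. Bending along totally geodesic hypersurfaces gives many deformations. For any homomorphism $Spin(n,1)\to G$, Kannaka and Kobayashi \cite{KK1,KK2} determined the largest Zariski closure that small deformations of cocompact lattices can reach.

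Complex hyperbolic manifolds have no totally geodesic real hypersurfaces, and the results for $\iota_{p,q}$ have pointed the other way. Goldman and Millson \cite{GM} answered Problem~\ref{prob} negatively for $q=1$ and $\Gamma$ cocompact. Infinitesimal deformations that leave the block do exist for some $\Gamma$, but a definite quadratic form obstructs them at second order. Corlette \cite{C} made this rigidity global. The method was extended to other embeddings in \cite{Kl,KKP,KZ}, and it gives one of the upper bounds in the classification of deformations of standard quotients in \cite{KK1}.

For $q\ge2$ the centralizer is noncompact, and the definite obstruction can be cancelled by moving in the centralizer at the same time. The difficulty is that this creates further cup-product equations in $H^2(\Gamma,\cdot)$, which are hard to control. We avoid them by deforming representations of a triangle group, where $H^2$ is known, and carrying the result over to $\Gamma$ by an exact functor.

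As in the theory of standard quotients, we also allow compact factors.

\begin{definition}
A \emph{twisted standard representation} is a product $\iota_{p,q}\cdot\tau$, where $\tau$ is a homomorphism from $\Gamma$ to the compact subgroup $SU(p-n)\times SU(q-1)$ of the centralizer.
\end{definition}

\section{Flexibility Results}

Our main result is the following. The lattice does not depend on $p$ and $q$.

\begin{theorem}\label{thm:main}
There is a torsion-free cocompact lattice $\Gamma\subset SU(2,1)$ with the following property. Let $p\ge10$ and $q\ge5$ be integers such that neither $p-10$ nor $q-5$ belongs to $\{1,4,7\}$.
\begin{enumerate}
\item There is a twisted standard representation $\iota_{p,q}\cdot\tau$ such that every neighborhood of it in $\Hom(\Gamma,SU(p,q))$ contains discrete, faithful, Zariski-dense representations.
\item If $p$ is even and $q$ is odd, then $\tau$ can be taken to be trivial.
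\item In each neighborhood, these representations include a family with
\[
\tfrac1{32}(p+q)^2+O(p+q)
\]
real parameters, in which every conjugacy class occurs only finitely often.
\end{enumerate}
\end{theorem}

Thus $\Gamma$ is isomorphic to a Zariski-dense discrete subgroup of every $SU(p,q)$ of real rank at least $18$, and of $SU(p,5)$ for every $p\ge18$. These subgroups are Anosov. The construction also works in complex dimension three.

\begin{theorem}\label{thm:three}
There is a non-uniform lattice $\Gamma\subset SU(3,1)$ such that every neighborhood of its standard representation in $\Hom(\Gamma,SU(11,7))$ contains faithful Zariski-dense representations.
\end{theorem}

Theorem~\ref{thm:main} has a consequence for discontinuous groups.

\begin{corollary}\label{cor}
Let $\Gamma,p,q$ be as in Theorem~\ref{thm:main}, and let $H$ be a reductive subgroup of $G=SU(p,q)$ such that $\iota_{p,q}(SU(2,1))$ acts properly on $G/H$. Then the standard discontinuous group $(\iota_{p,q}\cdot\tau)(\Gamma)$ for $G/H$ has arbitrarily small deformations into Zariski-dense discontinuous groups for $G/H$. This applies to $SU(2r,2s)/Sp(r,s)$ for all $r\ge9$ and $s\ge7$.
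\end{corollary}

For $s=1$, by contrast, the standard compact quotients of $SU(2r,2)/Sp(r,1)$ have no small nonstandard deformation \cite[Case~1]{KK1}.

\begin{remark}
The closest earlier results on cocompact lattices are these.
\newline\noindent(1) The standard representation is rigid up to its centralizer for $q=1$ \cite{GM,C}.
\newline\noindent(2) The same holds for the natural embeddings in $Sp(n,1)$, $U(2n,2)$ and $SO(4n,4)$ \cite{KKP}, and for embeddings that satisfy the positivity criteria of \cite{Kl,KZ}.
\newline\noindent(3) Representations with maximal Toledo invariant in classical Hermitian groups are rigid \cite{KM}; see also \cite{P}. The standard representation is not maximal when $p,q\ge 2$ are in our range.

A remark after the main theorem of \cite{KKP} says, without proof, that its method extends to $U(n+k,m)$. Read as a statement about $\iota_{p,q}$ for all $p$ and $q$, that remark is contradicted by Theorem~\ref{thm:main}(2). The theorem of \cite{KKP} itself, in which the centralizer is abelian, is not affected.
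\end{remark}

\begin{remark}
We do not solve Problem~\ref{prob} in full. The lattices are special Deligne--Mostow lattices, and we have no cocompact example with $n\ge3$ and no example with $2\le q\le4$. We do not claim that the representations in Theorem~\ref{thm:three} are discrete. The quotients in Corollary~\ref{cor} are not compact.
\end{remark}

Section~\ref{sec:conv} constructs the functor. It is Katz's middle convolution \cite{Katz,DR} taken in families, which is close to the Long--Moody construction for braid groups \cite{L,HN}. The point here is that its values factor through a fixed lattice. Section~\ref{sec:triangle} deforms representations of the triangle group, by the method that Goldman \cite{G} and Kim--Pansu \cite{KP} use for surface groups. Section~\ref{sec:closure} computes Zariski closures, and Section~\ref{sec:proofs} completes the proofs.

\section{Convolution for Deligne--Mostow Lattices}\label{sec:conv}

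Write $e(x)=e^{2\pi ix}$ and $\lambda=e(1/6)$. The \emph{exponents} of a matrix of finite order are the numbers $\beta\in[0,1)$ such that $e(\beta)$ is an eigenvalue, counted with multiplicity.

Let $n\in\{2,3\}$, and take $\mu_a$, $k_a$, $\cE_a$ $(a=1,2,3)$ from Table~\ref{tab:data}. They satisfy
\[
\frac n6+\mu_1+\mu_2+\mu_3=2,\qquad \frac1{k_a}=1-\frac16-\mu_a .
\]
The set $\cE_a$ consists of $0$ and the numbers $\beta\in[0,1)$ for which $e(\beta+1/6)$ is a $k_a$-th root of unity other than $1$. In particular $\mu_a\in\cE_a$.

\begin{table}[ht]
\begin{tabular}{c|c|c|c|c}
$n$ & $12(\mu_1,\mu_2,\mu_3)$ & $(k_1,k_2,k_3)$ & $12\,\cE_1$ & $12\,\cE_2=12\,\cE_3$\\ \hline
$2$ & $(6,7,7)$ & $(3,4,4)$ & $\{0,2,6\}$ & $\{0,1,4,7\}$\\
$3$ & $(6,6,6)$ & $(3,3,3)$ & $\{0,2,6\}$ & $\{0,2,6\}$
\end{tabular}
\medskip
\caption{The weights and the permitted exponents}\label{tab:data}
\end{table}

Fix distinct points $t_1,t_2,t_3\in\C$, and put $S=\C\smallsetminus\{t_1,t_2,t_3\}$. Let $\cC$ be the category of local systems $U$ on $S$ whose monodromies $A_a$ around $t_a$ have finite order, have their exponents in $\cE_a$, and satisfy
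\[
A_1A_2A_3=\lambda^{-n}.
\]
Let $B$ be the fundamental group of the space of $n$-element subsets $\{x_1,\dots,x_n\}$ of $S$. For $U\in\cC$, the local system
\[
L_U=U\otimes\Bigl(\prod_{i=1}^n(z-x_i)\Bigr)^{1/6}
\]
on $S\smallsetminus\{x_1,\dots,x_n\}$ has no monodromy at $z=\infty$. As the $x_i$ vary, the spaces
\[
\cV(U)=H^1(\PP^1,j_*L_U)
\]
form a local system. Here and below, $j$ is the inclusion of the complement of the punctures. So $\cV(U)$ is a representation of $B$.

For a local system $L$ on a punctured sphere with finite local monodromy, put
\[
d(L)=(\text{sum of the exponents at all punctures})-\rank L .
\]
A nondegenerate flat Hermitian form on $L$ induces a nondegenerate Hermitian form $Q$ on $H^1(\PP^1,j_*L)$, by Poincar\'e duality. The Hodge decomposition \cite{Z} and the Riemann--Roch theorem give its signature; see \cite[\S2]{DM} for rank one.

\begin{fact}\label{fact:hodge}
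With a sign convention that does not depend on $L$, the following holds. If the form on $L$ is positive definite and $L$ has no nonzero flat section, then $Q$ has signature $(d(L),d(L^*))$.
\end{fact}

We give $\cV(U)$ the $B$-invariant form $-Q$. If $U$ is unitary, its negative index is therefore
\begin{equation}\label{eq:h}
d(L_U)=(\text{sum of the exponents of }A_1,A_2,A_3)-\Bigl(1-\frac n6\Bigr)\rank U .
\end{equation}
Let $M\in\cC$ be the rank one system with exponents $(\mu_1,\mu_2,\mu_3)$, and put $V=\cV(M)$. This is the Lauricella representation, of signature $(n,1)$.

We name three kinds of loops in $B$. The half twist $s$ exchanges two nearby points $x_i$. The loop $m_a$ moves one $x_i$ around $t_a$, and $m_\infty$ moves one $x_i$ around $\infty$. The conjugates of $s,m_1,m_2,m_3$ generate $B$.

The weights $(1/6,\dots,1/6,\mu_1,\mu_2,\mu_3)$ satisfy Mostow's half-integrality condition. Some subset of them has sum $1$ when $n=3$, and none does when $n=2$. The uniformization theorem for these weights reads as follows.

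\begin{fact}[\cite{DM,Mo}]\label{fact:DM}
The image of $B$ in $PU(V)$ is a lattice, cocompact for $n=2$ and non-uniform for $n=3$. The quotient of the ball is the space of stable unordered $n$-tuples in $\PP^1$. In codimension one, the quotient map is branched with order $3$ along $x_i=x_j$, with order $k_a$ along $x_i=t_a$, and nowhere else.
\end{fact}

Since the ball is simply connected, the kernel $N$ of $B\to PU(V)$ is normally generated by
\begin{equation}\label{eq:rel}
s^3,\quad m_1^{k_1},\quad m_2^{k_2},\quad m_3^{k_3},\quad m_\infty .
\end{equation}
Let $\Lambda$ be the image of $B$ in $U(V)$.

\begin{proposition}\label{prop:functor}
\begin{enumerate}
\item The functor $\cV$ is exact, and
\[
\dim\cV(U)=\sum_{a=1}^3\rank(A_a-1)+(n-2)\rank U .
\]
\item The group $\Lambda$ is a lattice in $U(V)$ with finite abelianization. For every $U\in\cC$, the action of $B$ on $\cV(U)$ factors through $\Lambda$.
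\item The functor $\cV$ preserves irreducibility, is injective on isomorphism classes, and is injective on $\Ext^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functor $j_*$ is exact on local systems with finite local monodromy. The monodromy of $L_U$ at $x_i$ is the scalar $\lambda\ne1$, so $H^0$ and $H^2$ of $j_*L_U$ vanish. This gives exactness, and the Euler characteristic gives the dimension.

(2) We compute the action of the elements \eqref{eq:rel}. Each of $s$ and $m_a$ is supported in a disc $D$ containing two punctures. The monodromy of $L_U$ along $\partial D$ is $\lambda^2$ for $s$ and $\lambda A_a$ for $m_a$. Neither has the eigenvalue $1$. By the Mayer--Vietoris sequence, $\cV(U)$ is the direct sum of the cohomology of $D$ and that of the complementary disc. The loop acts trivially on the second summand.

Over $D$, the system $L_U$ is a sum of rank one systems, and we read off the action from their periods. (Passing between cohomology and periods inverts eigenvalues, which does not affect their orders.) For $s$, each summand contributes a line, with period
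\[
\int_{x_1}^{x_2}\bigl((z-x_1)(z-x_2)\bigr)^{1/6}dz=\text{const}\cdot(x_1-x_2)^{4/3}.
\]
The half twist multiplies it by $e(2/3)$, so $s^3$ acts trivially. For $m_a$, a summand with exponent $\beta=0$ has only one singular point in $D$ and contributes nothing. A summand with $\beta\neq0$ contributes a line, with period
\[
\int_{t_a}^{x_1}(z-t_a)^\beta(z-x_1)^{1/6}dz=\text{const}\cdot(x_1-t_a)^{\beta+7/6}.
\]
The loop multiplies it by $e(\beta+1/6)$. By the choice of $\cE_a$, the element $m_a^{k_a}$ acts trivially. Finally, the family of local systems $x_1^{-1/6}L_U$ extends across $x_1=\infty$. Hence $m_\infty$ acts by a scalar $\lambda^{\pm1}$ that does not depend on $U$.

It follows that $N$ acts on every $\cV(U)$ through one and the same character of finite order. So $\Lambda$ is a finite central extension of the lattice in Fact~\ref{fact:DM}. An element of $B$ that acts trivially on $V$ lies in the kernel of this character, and therefore acts trivially on every $\cV(U)$. The abelianization of $\Lambda$ is finite because $\Lambda$ is generated by conjugates of four elements of finite order.

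(3) Fix $x_2,\dots,x_n$ and let only $x_1$ move. The resulting restriction of $\cV(U)$ is the middle convolution $MC_\lambda(U')$, where $U'=U\otimes\prod_{i\ge2}(z-x_i)^{1/6}$; see \cite[Thm.~1.1]{DR}. We use the following result \cite{Katz}, \cite[Thm.~2.4]{DR}. Suppose that $U'$ has no rank one subsystem or quotient with nontrivial monodromy at fewer than two finite points. Then $MC_{\lambda^{-1}}MC_\lambda(U')\cong U'$, and $MC_\lambda(U')$ is irreducible if $U'$ is.

The hypothesis holds here. Any rank one subquotient is nontrivial at $x_2$, and it is also nontrivial at some $t_a$ because $\lambda^{-n}\ne1$. This proves the first two assertions. If $\cV$ splits an extension $U$ of $U_2$ by $U_1$, then $U\cong U_1\oplus U_2$ by the second assertion. Comparing the dimensions of $\Hom(U_2,\cdot)$ then shows that the extension itself splits.
\end{proof}

\section{Deformations over a Triangle Group}\label{sec:triangle}

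Let
\[
\Delta=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1^{12}=\gamma_2^{12}=\gamma_3^{12}=\gamma_1\gamma_2\gamma_3=1\rangle .
\]
Sending $U$ to $(A_1,A_2,\lambda^nA_3)$ makes $\cC$ a full subcategory of the $\Delta$-modules, closed under extensions and subquotients. For a $\Delta$-module $W$ we have $H^i(\Delta,W)=H^i(\PP^1,j_*W)$. The cup product makes $H^i(\Delta,W)$ dual to $H^{2-i}(\Delta,W^*)$.

The next definition and lemma apply to any finitely generated group $\Pi$. We use them for $\Delta$ and for $\Lambda$.

\begin{definition}
Let $E$ be a semisimple $\Pi$-module. A class $u\in H^1(\Pi,\End E)$ is \emph{irreducible} if its image in $H^1(\Pi,\Hom(F,E/F))$ is nonzero for every submodule $F$ other than $0$ and $E$.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $\pi_t$ be an analytic family of representations of $\Pi$ on $E$, with $\pi_0$ semisimple and with derivative $u\in H^1(\Pi,\End E)$ at $t=0$. Suppose that $t_\nu\to0$, $t_\nu\ne0$, and that $\pi_{t_\nu}$-invariant subspaces $F_\nu$ converge to $F$. Then $F$ is $\pi_0$-invariant, and the image of $u$ in $H^1(\Pi,\Hom(F,E/F))$ is zero.
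\end{lemma}

\begin{proof}
The invariance of $F$ is clear. Choose an invariant complement $F'$, and write $F_\nu$ as the graph of $T_\nu\colon F\to F'$, so that $T_\nu\to0$. Let $c$ be the $\Hom(F,F')$-component of the derivative cocycle. For $\gamma$ in a finite generating set, the invariance of $F_\nu$ gives
\[
\gamma\cdot T_\nu-T_\nu+t_\nu c(\gamma)=O(t_\nu^2+|t_\nu|\,\|T_\nu\|)=o(t_\nu).
\]
So $c$ is a limit of coboundaries. These form a finite-dimensional space, so $c$ is a coboundary.
\end{proof}

\begin{proposition}\label{prop:integrate}
Let $U_0\in\cC$ be semisimple, with a nondegenerate invariant Hermitian form. Let $u\in H^1(\Delta,\mathfrak{su}(U_0))$ be irreducible, with $u\cup u=0$. Then there is an analytic family $U_t\in\cC$ that preserves the form and has derivative $u$. For small $t\ne0$, the system $U_t$ is irreducible.
\end{proposition}

\begin{proof}
Put $\mathfrak g=\mathfrak{su}(U_0)$. On the product of the $SU(U_0)$-conjugacy classes of $A_1,A_2,A_3$, consider the map $(A_1',A_2',A_3')\mapsto\lambda^nA_1'A_2'A_3'$. Its differential at $(A_1,A_2,A_3)$ has kernel $Z^1(\Delta,\mathfrak g)$ and cokernel $H^2(\Delta,\mathfrak g)$. By the implicit function theorem, the fibre over $1$ is locally the zero set of an analytic map $\kappa\colon Z^1\to H^2$, with $\kappa(z)=z\cup z+O(|z|^3)$; compare \cite{G}.

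We claim that the linear map $[u,\cdot]\colon H^1\to H^2$ is onto. By duality, it suffices to show that an invariant $X\in\mathfrak g$ with $[X,u]=0$ is zero. Let $F$ be an eigenspace of $X$. It is a submodule, and the image of $u$ in $H^1(\Delta,\Hom(F,U_0/F))$ vanishes. So $F=U_0$ by irreducibility. Thus $X$ is a traceless scalar, and $X=0$.

Represent $u$ by a cocycle. The implicit function theorem now solves $t^{-2}\kappa(t(u+w))=0$ by an analytic function $w(t)$ with $w(0)=0$. This gives $U_t$. Its irreducibility follows from Lemma~\ref{lem:limit}.
\end{proof}

For $U,U'\in\cC$, put $\langle U,U'\rangle=d(\Hom(U,U'))$. Explicitly,
\begin{equation}\label{eq:pairing}
\langle U,U'\rangle=\sum_{a=1}^3\sum_{\beta,\beta'}\{\beta'-\beta\}-\rank U\cdot\rank U',
\end{equation}
where $\beta$ and $\beta'$ run over the exponents of $U$ and $U'$ at $t_a$, and $\{\cdot\}$ is the fractional part. This pairing is additive in each variable and constant under deformation. If $U$ and $U'$ are unitary, irreducible and not isomorphic, then by Fact~\ref{fact:hodge} the form $Q$ on $H^1(\Delta,\Hom(U,U'))$ has signature $(\langle U,U'\rangle,\langle U',U\rangle)$.

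The following criterion is a version of the balancing condition of Kim and Pansu \cite{KP}.

\begin{proposition}\label{prop:graph}
Let $U_1,\dots,U_r\in\cC$ be unitary, irreducible and pairwise non-isomorphic, and let $\varepsilon_1,\dots,\varepsilon_r$ be signs. For each ordered pair $i\ne j$ with $\langle U_i,U_j\rangle>0$, draw an arrow
\[
i\to j\ \text{ if }\varepsilon_i=\varepsilon_j,\qquad j\to i\ \text{ if }\varepsilon_i\ne\varepsilon_j .
\]
Suppose that this directed graph is strongly connected. Give $U_0=\bigoplus U_i$ the form that is $\varepsilon_i$ times the definite form on $U_i$. Then there is a class $u$ as in Proposition~\ref{prop:integrate}.
\end{proposition}

\begin{proof}
Every arrow lies on a directed cycle. Summing such cycles gives positive weights on all arrows, with equal inflow and outflow at each vertex. Let $f_{ij}=-f_{ji}$ be the net flow from $i$ to $j$.

On $H^1(\Delta,\Hom(U_i,U_j))$, the form $\varepsilon_i\varepsilon_jQ$ takes positive values exactly when $i\to j$, and negative values exactly when $j\to i$. So for each pair $i<j$ joined by an arrow, we can choose a class $u_{ji}\ne0$ there with $\varepsilon_i\varepsilon_jQ(u_{ji})=f_{ij}$. Put $u_{ij}=-\varepsilon_i\varepsilon_ju_{ji}^*$, and let all other blocks of $u$ be zero. Then $u\in H^1(\Delta,\mathfrak{su}(U_0))$. The cup product is skew-symmetric in degree one, so $Q(u_{ij})=-Q(u_{ji})$.

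The group $H^2(\Delta,\Hom(U_i,U_j))$ vanishes for $i\ne j$, and the trace identifies it with $\C$ for $i=j$. The $i$-th diagonal block of $u\cup u$ is therefore a constant times $\sum_jf_{ij}=0$. The submodules of $U_0$ are the partial sums of the $U_i$. Since the graph is connected, $u$ is irreducible.
\end{proof}

\section{Zariski Closures}\label{sec:closure}

When $V$ occurs exactly once, irreducibility at first order already forces Zariski density.

\begin{proposition}\label{prop:dense}
Let $U_t$ be as in Proposition~\ref{prop:integrate}. Suppose that $E=\cV(U_0)$ is the direct sum of $V$ and a representation $Z$ with bounded image. Let $(p,q)$ be the signature of $E$. Then the $\cV(U_t)$ form an analytic family $\rho_t\colon\Lambda\to U(p,q)$. For small $t\ne0$, the Zariski closure of $\rho_t(\Lambda)$ contains $SU(p,q)$.
\end{proposition}

\begin{proof}
The local conjugacy classes of $U_t$ are constant. So the spaces $\cV(U_t)$ and their nondegenerate Hermitian forms vary analytically, and we may identify them all with $E$. The determinant of $\rho_t$ is constant and of finite order, because $\Lambda$ has finite abelianization.

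Let $v\in H^1(\Lambda,\mathfrak{sl}(E))$ be the derivative of $\rho_t$. Applying the exact functor $\cV$ to $U_t$ modulo $t^2$ shows that $v$ is the image of $u$ under the map on $\Ext^1$. By Proposition~\ref{prop:functor}(3), each submodule of $E$ is $\cV(F)$ for a submodule $F$ of $U_0$, and $v$ is irreducible.

Let $\mathfrak h_t\subset\mathfrak{sl}(E)$ be the Lie algebra of the complex Zariski closure of $\rho_t(\Lambda)$. For small $t$ it is nonzero, because some element has an eigenvalue off the unit circle. Suppose that $\mathfrak h_t\ne\mathfrak{sl}(E)$ along a sequence $t\to0$, $t\neq0$. Along a subsequence, $\mathfrak h_t$ converges to a nonzero proper subspace $\mathfrak h$. Let $\mathfrak n$ be its normalizer in $\mathfrak{sl}(E)$. By Lemma~\ref{lem:limit} applied to $\Ad\rho_t$, both $\mathfrak h$ and $\mathfrak n$ are $\Lambda$-invariant, and $v$ maps to zero in the cohomology of $\Hom(\mathfrak h,\mathfrak{sl}(E)/\mathfrak h)$. The module $\mathfrak{sl}(E)/\mathfrak n$ embeds there as a direct summand. Hence
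\begin{equation}\label{eq:vn}
v\in H^1(\Lambda,\mathfrak n).
\end{equation}
The real Zariski closure of $\rho_0(\Lambda)$ contains $SU(V)$, acting trivially on $Z$. This follows from the Borel density theorem, since the image in $GL(Z)$ is relatively compact. Thus $\mathfrak n\supset\mathfrak{sl}(V)$.

Since $\dim V\ge3$, the isotypic components of $\mathfrak{sl}(E)$ under $\mathfrak{sl}(V)$ are $\mathfrak{sl}(V)$, $\Hom(V,Z)$, $\Hom(Z,V)$ and the trivial one. Therefore
\[
\mathfrak n=\mathfrak{sl}(V)\oplus\Hom(V,Z_1)\oplus\Hom(Z/Z_2,V)\oplus\mathfrak n_0,
\]
where $Z_1,Z_2\subset Z$ are $\Lambda$-submodules and $\mathfrak n_0$ centralizes $\mathfrak{sl}(V)$. As $\mathfrak n$ is a subalgebra, $\mathfrak n_0$ preserves $Z_1$ and $Z_2$. So $\mathfrak n$ preserves both $V\oplus Z_1$ and $Z_2$. By \eqref{eq:vn} and the irreducibility of $v$, we get $Z_1=Z$ and $Z_2=0$.

The subspaces $\mathfrak{sl}(V)$, $\Hom(V,Z)$ and $\Hom(Z,V)$ generate $\mathfrak{sl}(E)$. Hence $\mathfrak h$ is an ideal of a simple Lie algebra, a contradiction.
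\end{proof}

\section{Construction of the Deformations}\label{sec:proofs}

\subsection*{The cocompact lattice}
Let $n=2$. We use the six objects of $\cC$ in Table~\ref{tab:objects}. The signatures come from Proposition~\ref{prop:functor}(1) and \eqref{eq:h}, and the pairings from \eqref{eq:pairing}.

\begin{table}[ht]
\small
\begin{tabular}{c|ccc|c|rrrrrr}
 & \multicolumn{3}{c|}{$12\times$ exponents at} & signature & \multicolumn{6}{c}{$\langle U,\cdot\rangle$}\\
$U$ & $t_1$ & $t_2$ & $t_3$ & of $\cV(U)$ & $M$ & $P$ & $C_1$ & $C_2$ & $R_1$ & $R_2$\\ \hline
$M$   & $6$   & $7$   & $7$   & $(2,1)$ & $-1$ & $1$  & $0$  & $0$  & $0$  & $0$\\
$P$   & $2,6$ & $0,4$ & $0,4$ & $(4,0)$ & $0$  & $-1$ & $1$  & $1$  & $0$  & $1$\\
$C_1$ & $0$   & $1$   & $7$   & $(2,0)$ & $0$  & $1$  & $-1$ & $0$  & $0$  & $0$\\
$C_2$ & $0$   & $7$   & $1$   & $(2,0)$ & $0$  & $1$  & $0$  & $-1$ & $0$  & $0$\\
$R_1$ & $6$   & $1$   & $1$   & $(3,0)$ & $0$  & $1$  & $0$  & $0$  & $-1$ & $2$\\
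$R_2$ & $0,2$ & $0,7$ & $0,7$ & $(3,0)$ & $0$  & $0$  & $0$  & $0$  & $0$  & $-1$
\end{tabular}
\medskip
\caption{Irreducible unitary objects for $n=2$}\label{tab:objects}
\end{table}

We check that the rank two objects exist. If $\beta<\beta'$ are the exponents at $t_a$, write $A_a=e((\beta+\beta')/2)g_a$. We need $g_a\in SU(2)$ with eigenvalues $e^{\pm i\theta_a}$, where $\theta_a=\pi(\beta'-\beta)$. In both cases the three scalars have product $e(2/3)=\lambda^{-2}$, so the relation is $g_1g_2g_3=1$. Irreducible solutions correspond to nondegenerate geodesic triangles in the unit sphere $SU(2)$ with sides $\theta_a$. The sides are $(\pi/3,\pi/3,\pi/3)$ for $P$ and $(\pi/6,7\pi/12,7\pi/12)$ for $R_2$, and both triangles exist.

\begin{lemma}\label{lem:finite}
The representations $\cV(P)$, $\cV(C_1)$ and $\cV(C_2)$ have finite image.
\end{lemma}

\begin{proof}
The three systems have finite monodromy. For $P$, the $g_a$ are elements of order six in the binary tetrahedral group. So each $L_U$ is defined over the ring of integers of a cyclotomic field, and $\cV(U)$ preserves a lattice over that ring. It suffices to show that $Q$ is definite for every Galois conjugate of $L_U$.

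The exponents of $L_P$ lie in $\frac16\Z$, and an irreducible rank two system on $S$ is determined by its exponents. So the conjugates of $L_P$ are $L_P$ and $L_P^*$, and $Q$ is definite for both. The nonzero exponents of $L_{C_i}$ are $(1,7,2,2)/12$. Up to duality, its only other conjugate $L$ has exponents $(5,11,10,10)/12$. Then $d(L)=2$ and $d(L^*)=0$, so $Q$ is again definite.
\end{proof}

Let $\Gamma$ be a torsion-free normal subgroup of finite index in $\Lambda$ that lies in $[\Lambda,\Lambda]$ and acts trivially on $\cV(P)$, $\cV(C_1)$ and $\cV(C_2)$. It is a cocompact lattice in $SU(V)=SU(2,1)$. Every representation of $\Lambda$ has determinant one on $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: two unitary families.}
Apply Propositions~\ref{prop:graph} and~\ref{prop:integrate}, with all signs positive, to $P\oplus C_1$ and to $P\oplus C_1\oplus C_2$. The graphs are strongly connected, because $P\rightleftarrows C_i$. We obtain irreducible unitary objects arbitrarily close to these two sums. We call them objects of type $X_6$ and $X_8$, since their images under $\cV$ are positive definite of dimensions $6$ and $8$.

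Each neighborhood of either sum contains infinitely many isomorphism classes of them. Indeed, a unitary conjugacy class is compact, so an irreducible one cannot accumulate at a reducible system. Table~\ref{tab:objects} gives
\begin{gather*}
\langle X_8,X_8\rangle=\langle X_6,X_8\rangle=\langle X_8,X_6\rangle=\langle P,X_8\rangle=\langle X_8,P\rangle=1,\\
\langle M,X_8\rangle=\langle R_1,X_8\rangle=\langle X_8,R_2\rangle=1 .
\end{gather*}

\emph{Step 2: the graph.}
Take $M$ with sign $+$, one object $X$ of type $X_8$ with sign $+$, and $P$ with sign $-$. The graph contains
\[
M\to X,\qquad X\rightleftarrows P,\qquad P\to M,
\]
so it is strongly connected. The signature of the image under $\cV$ is $(2,1)+(8,0)+(0,4)=(10,5)$.

The graph stays strongly connected when we add any of the following objects.
\begin{itemize}
\item Further pairwise non-isomorphic objects of types $X_6$ and $X_8$, with any signs. Each is joined to $X$ in both directions.
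\item $C_1$ with sign $+$, or $C_2$ with sign $-$. Each is joined to $P$ in both directions.
\item $R_1$ with sign $+$. We have $P\to R_1\to X$.
\item $R_2$ with sign $-$. We have $P\to R_2\to X$.
\end{itemize}
In this way we can increase $p$ and $q$ independently by any number
\begin{equation}\label{eq:numbers}
6a+8b+2\delta+3\delta',\qquad a,b\ge0,\quad\delta,\delta'\in\{0,1\}.
\end{equation}
These are all the nonnegative integers except $1$, $4$ and $7$. We may take $a\le3$, and $\delta'=0$ for even numbers.

Let $U_0$ be the resulting sum, so that $\cV(U_0)$ has the prescribed signature $(p,q)$. By Propositions~\ref{prop:graph}, \ref{prop:integrate} and~\ref{prop:dense}, the restriction of $\cV(U_0)$ to $\Gamma$ is a limit of Zariski-dense representations in $SU(p,q)$.

\emph{Step 3: the base point.}
Let the objects of types $X_6$ and $X_8$ tend to $P\oplus C_1$ and $P\oplus C_1\oplus C_2$. Since $\Gamma$ acts trivially on $\cV(P)$ and $\cV(C_i)$, the restriction of $\cV(U_0)$ to $\Gamma$ tends to $\iota_{p,q}\cdot\tau$. Here $\tau$ is the sum of a trivial representation and of those $\cV(R_i)$ that were used. So $\iota_{p,q}\cdot\tau$ is also a limit of Zariski-dense representations. If $p$ is even and $q$ is odd, no $R_i$ is used and $\tau$ is trivial.

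The representation $\iota_{p,q}\cdot\tau$ is Anosov, being the inclusion of a cocompact lattice of a reductive subgroup of real rank one. Anosov representations form an open set, and they have discrete image and finite kernel \cite{GW}. As $\Gamma$ is torsion-free, all nearby representations are discrete and faithful. This proves (1) and (2).

\emph{Step 4: parameters.}
At an irreducible $U=U_t$ we have $H^2(\Delta,\mathfrak{su}(U))=0$. So the classes of nearby objects that preserve the form make up a manifold, of dimension
\[
\dim_\R H^1(\Delta,\mathfrak{su}(U))=2\langle U,U\rangle+2 .
\]
The last equality is the Euler characteristic formula. With $a\le3$ in \eqref{eq:numbers}, the sum $U_0$ consists of $b_0=(p+q)/8+O(1)$ objects of type $X_8$ and boundedly many others. Hence $\langle U,U\rangle=b_0^2+O(b_0)$, which gives the count in (3).

The images of these objects under $\cV$ are still Zariski-dense, because irreducibility of the adjoint representation is an open condition. They are pairwise non-isomorphic by Proposition~\ref{prop:functor}(3). Finally, two representations of $\Lambda$ with the same irreducible restriction to the normal subgroup $\Gamma$ differ by a character, and $\Lambda$ has only finitely many characters. This proves (3).
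\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The group $L=SU(2,1)\times SU(p-2)\times SU(q-1)$ has real rank one and acts properly on $G/H$. It contains $(\iota_{p,q}\cdot\tau)(\Gamma)$ as a cocompact lattice. By Kassel's stability theorem \cite[Thm.~1.3]{Kas}, all small deformations of this lattice in $G$ act properly discontinuously on $G/H$. They act freely since $\Gamma$ is torsion-free. Now apply Theorem~\ref{thm:main}(1).

For $H=Sp(r,s)$, the coordinates of a Cartan projection of $H$ come in equal pairs, while those of $L$ have the form $(t,0,\dots,0)$. So $L$ acts properly on $G/H$, by Kobayashi's criterion \cite[Thm.~4.1]{Ko}.
\end{proof}

\subsection*{The lattice in dimension three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $n=3$. Besides $M$, we use four rank one objects. The system $W$ has exponents $(1/6,1/6,1/6)$. For $a=1,2,3$, the system $Y_a$ has exponent $1/2$ at $t_a$ and $0$ at the other two points. By \eqref{eq:h}, the representations $\cV(W)$ and $\cV(Y_a)$ are positive definite, of dimensions $4$ and $2$. All exponents lie in $\frac16\Z$, so they have finite image, as in Lemma~\ref{lem:finite}. Let $\Gamma$ be a subgroup of finite index in $[\Lambda,\Lambda]$ that acts trivially on them. It is a non-uniform lattice in $SU(3,1)$.

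Put $Y_0=M$. Formula \eqref{eq:pairing} gives
\[
\langle Y_0,W\rangle=\langle W,Y_a\rangle=1,\qquad\langle W,Y_0\rangle=\langle Y_a,W\rangle=0\qquad(a=1,2,3).
\]
So $H^1(\Delta,\Hom(Y_a,W))$ is a line for $0\le a\le3$. It has a generator $c_a$ with $Q(c_0)=1$ and $Q(c_a)=-1$ for $a\geq1$. Let
\[
U_0=Y_0\oplus Y_1\oplus Y_2\oplus Y_3\oplus(W\otimes\C^{1,1}),
\]
with signs $(\varepsilon_0,\varepsilon_1,\varepsilon_2,\varepsilon_3)=(+,-,+,+)$ on the first four summands. The signature of $\cV(U_0)$ is
\[
(3,1)+(0,2)+(4,0)+(4,4)=(11,7).
\]

Give $\C^{1,1}$ the form $|z_1|^2-|z_2|^2$, and take the null vectors
\[
v_0=(1,1),\quad v_1=(1,-1),\quad v_2=(1,i),\quad v_3=(1,-i).
\]
Write $v^\dagger$ for the linear form that $v$ defines, and put
\[
u=\sum_{a=0}^3\bigl(c_a\otimes v_a-\varepsilon_a\,c_a^*\otimes v_a^\dagger\bigr)\in H^1(\Delta,\mathfrak{su}(U_0)).
\]
The blocks of $u\cup u$ between non-isomorphic summands lie in zero groups. The block at $Y_a$ is a multiple of $v_a^\dagger v_a=0$. The block at $W\otimes\C^{1,1}$ is a multiple of
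\[
\sum_{a=0}^3\varepsilon_aQ(c_a)\,v_av_a^\dagger=v_0v_0^\dagger+v_1v_1^\dagger-v_2v_2^\dagger-v_3v_3^\dagger=0 .
\]
Thus $u\cup u=0$.

To see that $u$ is irreducible, let $F$ be a submodule such that the image of $u$ in $H^1(\Delta,\Hom(F,U_0/F))$ is zero. It is the sum of some of the $Y_a$ and of $W\otimes F'$, with $F'\subset\C^{1,1}$. If $Y_a\subset F$, then $v_a\in F'$. If $Y_a\not\subset F$, then $F'\subset v_a^\perp=\C v_a$. So $F'$ cannot be a line, for it would equal all four lines $\C v_a$. If $F'=0$ then $F=0$, and if $F'=\C^{1,1}$ then $F=U_0$.

Propositions~\ref{prop:integrate} and~\ref{prop:dense} now give an analytic family $\rho_t\colon\Gamma\to SU(11,7)$, with $\rho_0=\iota_{11,7}|_\Gamma$, that is Zariski-dense for small $t\ne0$. For each $\gamma\ne1$ we have $\rho_0(\gamma)\neq1$, so the equation $\rho_t(\gamma)=1$ has only isolated solutions. Hence $\rho_t$ is faithful for all but countably many $t$.
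\end{proof}

\end{document}
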